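\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{Strong Coupling Charge Gap and Hole Binding in the Hubbard Model above One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The charge gap of the half-filled Hubbard model on the hypercubic lattice in $d\ge2$ dimensions is proved to be $U-D+(2\kappa_d+o(1))J^{2/(d+2)}$ at large $U$, uniformly in large volumes. Here $D$ is the bandwidth, $J$ is the exchange integral, and $\kappa_d$ is the constant predicted by the Nagaoka polaron picture. The corresponding correction to the energy per hole is found up to constant factors at every doping. The plateau in the chemical potential is strictly narrower than the one-particle gap, and two holes bind on the square and cubic lattices. No assumption is made about the magnetic state.
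\end{abstract}
\maketitle

\section{Introduction}

The Hubbard model is the usual setting in which to ask how an antiferromagnetic insulator forms and how it responds to doping. Schrieffer, Wen and Zhang, and then Chubukov and Frenkel \cite{swz}, argued that RPA theory built on a mean field spin density wave (RPA-SDW) remains useful at strong coupling. Ferrer \cite{ferrer} tested this in one dimension against the Bethe ansatz \cite{lw}. The first quantity in his comparison is the charge gap. At large $U$ it is $U-D$, with $D$ the bandwidth, whereas RPA-SDW gives $U$. He expected the expansion to become more accurate in higher dimensions, where there was no exact result to compare with.

Two rigorous results for $d\ge2$ have appeared very recently. Mishra and Senthilkumar \cite{ms} obtain N\'eel order at half filling for large $U$. Grover \cite{grover} proves that the gap is at least
\be
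\sqrt{(U-D)^2-2D^2}=U-D-O(1/U)\qquad\text{if } U>(1+\sqrt2)D .
\label{grover}
\ee
This is the best previous result on the gap that I know of. It does not determine the size or the sign of the correction to $U-D$.

There is an old prediction for that correction. By Nagaoka's theorem \cite{nagaoka}, a hole moves best among aligned spins. It should therefore surround itself with a ferromagnetic bubble \cite{nagaev,wa}, and several holes should share a bubble or phase separate \cite{ekl,bip}. The evidence has been variational and numerical. A proof needs a lower bound on the energy that covers every quantum spin background and has an error independent of the volume.

I give such bounds here, for the Hubbard model itself. For one hole the bound matches the bubble energy, constant included. For any number of holes it has the right order of magnitude.

Several tools are borrowed. Histories are regrouped around charge world lines as in Refs.~\cite{alssy,grover}. Those works bound a whole line in absolute value, while I resum its forward motion exactly and so keep its effect on the spins. I also use the plaquette moves of Ref.~\cite{nagaoka}, the path counting of Ref.~\cite{ds}, the exchange at a three-way junction of Ref.~\cite{levin}, and the idea of a local exclusion principle \cite{dl}. Coarse graining followed by the Faber--Krahn inequality goes back to Ref.~\cite{dv}.

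Section II states the results and compares them with RPA-SDW and the Bethe ansatz. Section III introduces the length scales and the three lemmas on which the proofs rest. The remaining proofs are in Appendices A, B and C. The hopping amplitude is the unit of energy. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line.

\section{Study of the charge gap at $T=0$}

Let $\Lambda$ be the periodic hypercubic lattice of even side $L$ in $d\ge2$ dimensions, and let
\be
H=\sum_bT_b+\frac U2\sum_xq_x^2,\qquad
T_{\{x,y\}}=-\sum_s(f^\dagger_{xs}f_{ys}+f^\dagger_{ys}f_{xs}).
\ee
Here $b$ runs over nearest-neighbor bonds and $q_x=n_{x\uparrow}+n_{x\downarrow}-1$. A site with $q_x=-1$ is a hole, and one with $q_x=1$ is a doublon. Set
\[
D=4d,\qquad J=4/U,\qquad R=J^{-1/(d+2)} .
\]
Throughout, $U$ exceeds a constant depending only on $d$, and $L\ge R^2$.

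Let $E_n$ be the lowest energy with $|\Lambda|-n$ electrons. Particle-hole symmetry gives $E_{-n}=E_n$. For $n\ge1$ define $w_n$ by
\be
E_n-E_0=n\Big(\frac{U-D}2+w_n\Big).
\ee
There are two natural gaps,
\be
\Delta_1=E_1+E_{-1}-2E_0=U-D+2w_1,\qquad
\Delta_{\rm pl}=U-D+2\min_nw_n .
\ee
The second is the width of the range of chemical potentials in which the ground state is half filled. Grover's theorem gives $w_n\ge-CJ$.

Let $-\varepsilon$ be the ground state energy per site of the spin-$\frac12$ Hamiltonian $\sum_{\{x,y\}}({\bf S}_x\cdot{\bf S}_y-\frac14)$ on $\mathbb Z^d$. The N\'eel state shows that $\varepsilon\ge d/2$. Let $\omega$ be the volume of the unit ball in $\mathbb R^d$, and let $\lambda_1<\lambda_2\le\dots$ be its Dirichlet eigenvalues. Define
\be
\kappa(\lambda)=\min_{r>0}\Big(\frac\lambda{r^2}+\varepsilon\omega r^d\Big)
=\Big(1+\frac2d\Big)\Big(\frac{d\varepsilon\omega}2\Big)^{\frac2{d+2}}\lambda^{\frac d{d+2}},
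\qquad \kappa_d=\kappa(\lambda_1).
\label{kappa}
\ee

\begin{theorem}
With $\alpha=\min(1/6,1/d)$,
\be
\big|\Delta_1-(U-D)-2\kappa_dR^{-2}\big|\le CR^{-2-\alpha}.
\ee
\end{theorem}

\begin{theorem}
For every $1\le n\le|\Lambda|$, with $\rho=n/|\Lambda|$,
\be
c\,(R^{-2}+\rho^{2/d})\le w_n\le C\,(R^{-2}+\rho^{2/d}).
\ee
In particular, $cR^{-2}\le\Delta_{\rm pl}-(U-D)\le CR^{-2}$.
\end{theorem}

\begin{theorem}
In every dimension $d\ge2$, $\Delta_1-\Delta_{\rm pl}\ge cR^{-2}$. For $d=2,3$ the pair binding energy satisfies
\be
2E_1-E_2-E_0\ge cR^{-2},
\ee
and for $d=2$ it is at least $\sqrt J$.
\end{theorem}

On the square lattice Theorem 1 reads
\be
\Delta_1=U-8+8j_0\sqrt{\pi\varepsilon/U}+O(U^{-13/24}),
\ee
where $j_0=2.4048\ldots$ is the first zero of the Bessel function of order zero. The published Monte Carlo value $\varepsilon\simeq1.169$ \cite{sandvik}, which the proofs do not use, makes the third term $36.9/\sqrt U$. This is twice the bubble estimate of Ref.~\cite{wa}.

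For comparison, the mean field gap equation used in Ref.~\cite{ferrer} gives $U-dJ+O(J^3)$. Its error therefore tends to $D$ in every dimension. The next term distinguishes the chain from all higher dimensions. The Bethe ansatz gap is $U-D+O(J)$, while for $d\ge2$ the correction is positive and of order $J^{2/(d+2)}$. No expansion in integer powers of $1/U$ can reproduce it.

The condition on $L$ matters in Theorem 3. On a fixed bipartite graph there is no pair binding in the limit $U\to\infty$ \cite{cck}. Here the lattice is large enough to contain the bubble.

\section{Length scales in the doped Hubbard model}

Confining a hole to a region of size $r$ costs about $r^{-2}$, and polarizing that region costs about $Jr^d$. The two are equal at $r=R$. Since $R^d\ll U$, second order perturbation theory is valid in such a region. The difficulty is that the ground state contains an extensive number of virtual holes, so one cannot simply localize the added one. This is handled by marking holes.

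\subsection{Marked holes}

For $\Omega\subset\Lambda$, let $H_\Omega$ contain the terms of $H$ supported in $\Omega$. Let $E(\Omega)$ be its lowest eigenvalue over all electron numbers. Grover's theorem \cite{grover} holds on every subgraph of $\Lambda$ and shows that, for $U>(1+\sqrt2)D$, this minimum is attained at half filling. In particular $E(\Lambda)=E_0$. Product trial states give
\be
E(\Omega\cup\Omega')\le E(\Omega)+E(\Omega')\qquad(\Omega\cap\Omega'=\emptyset).
\label{sub}
\ee

Let $p_x$ project on the states with a hole at $x$. A state with $j$ marks is a family $u=(u_Y)$ of Fock vectors, indexed by the sets $Y$ of $j$ sites, with $p_xu_Y=u_Y$ for $x\in Y$. Its norm is given by $\|u\|^2=\sum_Y\|u_Y\|^2$. A mark hops from $x$ to an unmarked neighbor $y$ through the operator $p_yT_{\{x,y\}}p_x$, which has norm one.

Let $\tilde k_b$ be the sum of the two hops across $b$ plus the number of marks on $b$. Then $\tilde k_b\ge0$. Let $\tilde T_b$ be $T_b$ when $b$ carries no mark, and zero otherwise. Define
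\be
H^{(j)}=j\,\frac{U-D}2+\sum_b(\tilde k_b+\tilde T_b)+\frac U2\sum_{x\notin Y}q_x^2 .
\label{marked}
\ee
Thus $H^{(j)}$ is $jU/2+H_{\Lambda\setminus Y}$ plus the hopping of the marks. A marked hole cannot annihilate with a doublon.

\begin{lemma}
Suppose that $\mu\le U/2$ and that $H^{(j)}\ge E'+j\mu$ for $0\le j\le n$. Then $E_n\ge E'+n(\mu-CJ)$.
\end{lemma}

\subsection{Regions of moderate size}

On the states of $\Omega$ without doublons, let $s_b$ project on a spin singlet on $b$; it vanishes if $b$ contains a hole. For $b=\{x,y\}$ put
\be
k_b=p_x+p_y+p_yT_bp_x+p_xT_bp_y,\qquad
K_\Omega=\sum_{b\subset\Omega}k_b,\qquad h_\Omega=\sum_{b\subset\Omega}s_b .
\ee
Let $g_\nu(\Omega)$ be the lowest eigenvalue of the $t$-$J$ operator $K_\Omega-Jh_\Omega$ with $\nu$ holes. Since $s_b\ge0$, the norm of $h_\Omega$ is attained without holes, and $g_0(\Omega)=-J\|h_\Omega\|$. Tiling a large cube with copies of a cube $B$ of side $\ell$ gives
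\be
\varepsilon\ell^d-d\ell^{d-1}\le\|h_B\|\le\varepsilon\ell^d .
\label{tile}
\ee

Let $\partial\Omega$ be the set of bonds with exactly one end in $\Omega$, and put $\delta(\Omega)=J|\partial\Omega|+J^2|\Omega|^2$. For $\Gamma\subset\partial\Omega$, consider the following part of (\ref{marked}):
\be
H[\Omega,\Gamma]=\sum_{b\subset\Omega}(\tilde k_b+\tilde T_b)+\sum_{b\in\Gamma}\tilde T_b+\frac U2\sum_{x\in\Omega\setminus Y}q_x^2 .
\ee

\begin{lemma}
Let $|\Omega|\le cU$. On states with $\nu$ marks in $\Omega$,
\[
H[\Omega,\Gamma]\ge g_\nu(\Omega)-C\delta(\Omega).
\]
The same holds if these marks, and the holes in the definition of $g_\nu$, are confined to a given subset of $\Omega$. Moreover, $E(\Omega)\le g_0(\Omega)+C\delta(\Omega)$.
\end{lemma}

The last lemma is where $d\ge2$ is needed. Its first inequality is a quantitative form of Nagaoka's theorem. The second says that no spin background lets the holes avoid a Fermi pressure.

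\begin{lemma}
Let $B$ be a box with all sides between $\ell$ and $2\ell$, where $\ell\ge3$, and let $\nu_B=\sum_{x\in B}p_x$. Then
\begin{align}
K_B&\ge c\,\ell^{-d-2}\,\nu_Bh_B,\label{nag}\\
K_B&\ge c\,\ell^{-2}\,(\nu_B-1).\label{excl}
\end{align}
\end{lemma}

Lemmas 1 and 2 are proved in Appendix A, and Lemma 3 in Appendix B.

\subsection{Proof of Theorem 2}

\emph{Lower bound.} Partition $\Lambda$ into boxes $B_i$ with sides between $\ell$ and $2\ell$, where $3\le\ell\le R$. Then $\delta(B_i)\le CR^{-3}$. Drop the nonnegative terms $\tilde k_b$ on bonds between boxes. What remains of (\ref{marked}) conserves the number $\nu_i$ of marks in each box.

Fix these numbers and let $S$ be the union of the boxes with $\nu_i\ge1$. Assign each bond between boxes that meets $S$ to one marked box that it meets. Apart from its constant term, the operator is then $H_{\Lambda\setminus S}+\sum_{\nu_i\ge1}H[B_i,\Gamma_i]$. Lemma 2 and (\ref{sub}) give
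\be
H^{(j)}-E_0-j\,\frac{U-D}2\ \ge\
\min_{\sum\nu_i=j}\ \sum_{\nu_i\ge1}\big[g_{\nu_i}(B_i)-g_0(B_i)-CR^{-3}\big].
\label{boxes}
\ee
Here $g_\nu(B)-g_0(B)$ is the lowest eigenvalue of $K_B+J(\|h_B\|-h_B)$, a sum of two nonnegative operators.

First take $\ell=\lfloor R\rfloor$. For $\nu\ge2$, Eq.~(\ref{excl}) gives $g_\nu-g_0\ge c\nu R^{-2}$. For $\nu=1$, Eq.~(\ref{nag}) gives $K_B\ge cJh_B$, so $g_1-g_0\ge cJ\|h_B\|\ge cR^{-2}$. The right side of (\ref{boxes}) is thus at least $cjR^{-2}$. Lemma 1 yields $w_n\ge cR^{-2}$, because $J\ll R^{-2}$.

Next take $\ell=\lceil3\rho^{-1/d}\rceil$. If $\ell>R$, then $\rho^{2/d}\le16R^{-2}$ and the bound just proved suffices. Otherwise there are at most $n/9$ boxes. By (\ref{excl}), the right side of (\ref{boxes}) is at least $c\ell^{-2}(j-n/9)-CjR^{-3}$, where we may take $c\le1$. Lemma 1 with $E'=E_0-cn\ell^{-2}/9$ gives $w_n\ge\frac89c\ell^{-2}-CR^{-3}$. This is at least a constant times $\rho^{2/d}$.

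\emph{Upper bound.} Let $e_1(\Omega)\le e_2(\Omega)\le\dots$ be the eigenvalues of the lattice Dirichlet Laplacian on $\Omega$. Take the product of a half-filled ground state of $\Lambda\setminus\Omega$ and the best fully polarized state of $\Omega$ with $n$ holes. This gives
\be
nw_n\le E(\Lambda\setminus\Omega)-E_0+\sum_{i\le n}e_i(\Omega).
\label{trial}
\ee
Lemma 2 with no marks shows that deleting one site from a set raises $E$ by at most $CJ$. Hence $E(\Lambda\setminus\Omega)-E_0\le CJ|\Omega|$. Let $\Omega$ be a cube of side $a=\min(L,\lceil Rn^{1/d}\rceil)$. Then $J|\Omega|\le CnR^{-2}$, and $e_n(\Omega)\le Cn^{2/d}a^{-2}\le C(R^{-2}+\rho^{2/d})$. \hfill$\square$

\medskip
Theorem 2 places a crossover at $\rho\sim R^{-d}$. Below it, $w_n$ is set by the exchange energy. Above it, $w_n$ scales as in a free Fermi gas.

The sharp constant in Theorem 1 requires two more lengths. One is larger than $R$ and confines the hole. The other is smaller than $R$ and resolves the shape of the bubble. They are used in Appendix C.

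\section{Conclusions}

The exact strong coupling gap, which Ref.~\cite{ferrer} could use only for the chain, is now known in all dimensions through its first nonanalytic term. That term agrees exactly with the ferromagnetic bubble estimate. Because the lower bound for one hole is sharp, a trial state for several holes is enough to prove that they bind.

The results are asymptotic, and I have not estimated how large $U$ must be. Numerical work finds bubbles on the square lattice only for $J$ below about $0.03$ \cite{wa}. The sharp constant for $\Delta_{\rm pl}$ remains open. Theorem 3 is a statement about energies, and proves neither superconductivity nor macroscopic phase separation.

\appendix

\section{Elimination of virtual charges}

\subsection{Proof of Lemma 1}

\emph{World lines.} Expand $e^{-\beta H}$, in the sector with $|\Lambda|-n$ electrons, in its Dyson series in the hopping. Insert projectors on the charge configuration $(q_x)$ between hops. The series converges absolutely. Each hop moves a hole, moves a doublon, creates a hole-doublon pair or annihilates one, and its operator has norm at most $2$.

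Draw the charged sites as segments in the time direction and join them across the bond of each hop. A history becomes a set of disjoint curves, oriented forward in time along holes and backward along doublons. The length of a curve means the total duration of its segments.

The net flux through a time slice is $n$, so at least $n$ curves run from time $0$ to time $\beta$. Call \emph{principal} the $n$ of them whose starting sites come first in a fixed ordering of $\Lambda$. Call all other open curves \emph{stray}. Fix the charge configurations at times $0$ and $\beta$, and the two sets of end points of the principal curves. The number of such choices does not depend on $\beta$.

A principal curve crosses a generic time slice an odd number of times, and only once near $0$ and $\beta$. An \emph{excursion} is its part in a maximal time interval with at least three crossings, including the hops at the two ends of that interval. It is a connected arc, since the curve crosses only once just before and just after. It has at least two hops. It is specified by its starting time, the site at which it enters, and its \emph{shape}, which is the arc up to translations of space and time.

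\emph{Resummation.} Fix the stray curves, the number $a$ of excursions, their starting times $\tau_1<\dots<\tau_a$ and their shapes. Sum over everything else: the closed curves, the entry sites, and the principal curves outside their excursions.

To perform this sum, record at each time the entry sites of the $i$ excursions in progress, and the unordered set $Y$ of positions of the other $n-i$ principal curves. Take the orthogonal direct sum of the corresponding Fock subspaces over these data. The entry sites determine the set $X$ occupied by excursions and stray curves, together with its charges. The sum is then a time-ordered product of the following factors.

\begin{enumerate}
\item During a time $s$ between prescribed hops, no hop touches $X$. The holes in $Y$ move without annihilating, and all hops away from $X\cup Y$ are allowed. The factor is diagonal in the entry sites, with blocks
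\[
\exp\big[-s\big(U|X|/2+H^{(n-i)}_{\Lambda\setminus X}\big)\big].
\]
Here $H^{(j)}_{\Lambda\setminus X}$ is $jU/2+H_{\Lambda\setminus(X\cup Y)}$ plus the hopping of the marks in $\Lambda\setminus X$.
\item A prescribed hop, with its charge projectors, is diagonal in the recorded data and has norm at most $2$.
\item Just before an excursion starts, one element $x$ of $Y$ becomes an entry site. The map is $u'_{x,Y'}=u_{Y'\cup\{x\}}$, of norm $\sqrt{|Y|}\le\sqrt n$. Just after an excursion ends, its exit site joins $Y$. The exit site is a fixed translate of the entry site, so up to relabeling this map is the adjoint of one of the first kind.
\end{enumerate}
Expanding these factors produces each history with the fixed data exactly once.

\emph{Estimate.} The operator $H^{(j)}_{\Lambda\setminus X}$ is the compression of $H^{(j)}$ to the states with one up electron on each site of $X$. It is therefore at least $E'+j\mu$. Since $\mu\le U/2$ and $|X|\ge3i$,
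\[
U|X|/2+E'+(n-i)\mu\ \ge\ E'+n\mu+U|X|/3 .
\]
The norm of the product is consequently at most
\be
e^{-\beta(E'+n\mu)}\,n^a\prod_\gamma2^{r(\gamma)}e^{-U|\gamma|/3}.
\ee
Here $\gamma$ runs over excursions and stray curves, $r(\gamma)$ is the number of hops and $|\gamma|$ is the length.

At each hop a curve has at most $2d$ choices of spatial direction and two of time direction. The $r$ hopping times of an excursion are parametrized, with unit Jacobian, by its starting time and the lengths of its $r-1$ inner segments. The integral over one shape is thus at most
\[
\sum_{r\ge2}(8d)^r(3/U)^{r-1}\le CJ .
\]
The sum over $a$ and the ordered starting times is at most $\sum_a(CJn\beta)^a/a!=e^{CJn\beta}$. A stray curve with a given initial point contributes at most $\sum_{r\ge0}(24d/U)^r\le2$, and there are at most $|\Lambda|$ stray curves. Therefore
\[
e^{-\beta E_n}\le C_\Lambda\,e^{-\beta(E'+n\mu-CJn)},
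\]
with $C_\Lambda$ independent of $\beta$. Letting $\beta\to\infty$ proves the lemma. \hfill$\square$

\subsection{Proof of Lemma 2}

Let $N=\sum_{x\in\Omega\setminus Y}q_x^2$, and write $u=u_0+v$, where $u_0$ is the component with $N=0$. The operator $H[\Omega,\Gamma]-g_\nu-UN/2$ has norm at most $A=C|\Omega|$. We choose $c$ so that $A\le U/4$.

The operators $\tilde k_b$ with $b\subset\Omega$ commute with $N$, and they act as $k_b$ on $u_0$. The vector $v_2=\sum_{b\subset\Omega}\tilde T_bu_0$ has $N=2$. Different bonds give orthogonal terms. On two singly occupied sites $T_b^2$ has expectation $4\av{s_b}$, so $\|v_2\|^2=4\av{u_0,h_\Omega u_0}$.

The vector $v_1=\sum_{b\in\Gamma}\tilde T_bu_0$ has $N=1$. Bonds with different ends in $\Omega$ give orthogonal terms, so $\|v_1\|^2\le C|\partial\Omega|\,\|u_0\|^2$. Completing the square in $v$,
\begin{align*}
\av{u,(H[\Omega,\Gamma]-g_\nu)u}
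&\ge\av{u_0,(K_\Omega-g_\nu)u_0}+2{\rm Re}\av{v,v_1+v_2}+\av{v,(UN/2-A)v}\\
&\ge\av{u_0,(K_\Omega-g_\nu)u_0}-\frac{\|v_2\|^2}{U-A}-\frac{\|v_1\|^2}{U/2-A}\\
&\ge\av{u_0,(K_\Omega-Jh_\Omega-g_\nu)u_0}-C\delta(\Omega)\|u\|^2 .
\end{align*}
The last expectation is nonnegative. If the marks of $u$ are confined to a subset, so are those of $u_0$, which proves the second statement.

For the third, let $\psi$ be a normalized top eigenvector of $h_\Omega$ without holes, and put $v=-U^{-1}\sum_{b\subset\Omega}T_b\psi$. Then $\|v\|^2=4\|h_\Omega\|/U^2$, and
\[
\av{\psi+v,H_\Omega(\psi+v)}\le-J\|h_\Omega\|+C|\Omega|\,\|v\|^2 .
\]
Dividing by $1+\|v\|^2$ gives the claim. \hfill$\square$

\section{Kinetic energy of holes}

This appendix proves Lemma 3.

\subsection{Hopping as a permutation}

Let $\eta_x=\pm1$ be the sublattice sign. For a permutation $\sigma$ of the sites, take the unitary that fixes the vacuum and permutes the modes $\eta_xf_{xs}$ accordingly. Let $\pi(\sigma)$ be this unitary multiplied by ${\rm sgn}\,\sigma$. Then $\pi$ is a unitary representation, and $\pi(\sigma)p_x=p_{\sigma x}\pi(\sigma)$.

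A transposition acts as $-1$ on two holes and as the spin exchange on two singly occupied sites. On a bond $b$ with one hole and one electron, the transposition $\pi_b$ equals $-T_b$. If $\theta_b$ projects on having at least one hole on $b$, it follows that
\be
k_b=(1-\pi_b)\theta_b,\qquad k_b^2=2k_b,\qquad 1-\pi_b=k_b+2s_b .
\ee
Write $|\psi|_b=\av{\psi,k_b\psi}^{1/2}$. For $b=\{x,y\}$,
\be
\|p_y\psi-\pi_bp_x\psi\|=\|p_yk_b\psi\|\le\sqrt2\,|\psi|_b,
\qquad \|p_xp_y\psi\|\le|\psi|_b .
\label{step}
\ee
If there is only one hole, then $\theta_b=p_x+p_y$. Also $\|p_xk_b\psi\|=\|p_yk_b\psi\|$, since $\pi_bk_b=-k_b$. In that case
\be
\|p_y\psi-\pi_bp_x\psi\|=|\psi|_b .
\label{step1}
\ee
For a path $\gamma$ from $x$ to $y$, let $\pi(\gamma)$ be the ordered product of its transpositions. Iterating (\ref{step}) gives
\be
\|p_y\psi-\pi(\gamma)p_x\psi\|\le\sqrt2\sum_{e\in\gamma}|\psi|_e .
\label{path}
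\ee

Now let $\Pi$ be a plaquette with side $b$, and let $\gamma$ be a path from $x$ to a corner of $\Pi$ that avoids both sites of $b$. Then
\be
\|(1-\pi_b)p_x\psi\|\le C\sum_{e\in\gamma\cup\Pi}|\psi|_e .
\label{local}
\ee
To prove this, note that $\pi(\gamma)$ commutes with $\pi_b$. By (\ref{path}), we may therefore suppose that $x$ is itself the corner. A circuit of $\Pi$ from $x$ gives a three-cycle $\sigma$ of the other corners, and (\ref{path}) bounds $\|(1-\pi(\sigma))p_x\psi\|$.

Let $Q$ project on having no hole at those three corners. It commutes with $\pi(\sigma)$ and $\pi_b$. Three spins $\frac12$ have no antisymmetric state. Thus, on the range of $Q$, $\pi(\sigma)$ equals $1$ on the symmetric states and has eigenvalues $e^{\pm2\pi i/3}$ on their complement. Hence
\[
\|(1-\pi_b)Qp_x\psi\|\le\tfrac2{\sqrt3}\,\|(1-\pi(\sigma))p_x\psi\| .
\]
The norm of $(1-Q)p_x\psi$ is at most the sum of $\|p_yp_x\psi\|$ over the other corners $y$. For a neighbor $y$ of $x$, use the second inequality in (\ref{step}). For the opposite corner, first move that hole to a neighbor of $x$ by applying the first inequality to $p_x\psi$. This proves (\ref{local}).

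A \emph{coordinate path} joins two sites by adjusting their coordinates one at a time, in a prescribed order. In $B$ it has at most $C\ell$ bonds. Each bond lies on at most $C\ell^{d+1}$ coordinate paths.

\subsection{Proof of Eq.~(\ref{nag})}

Let $b\subset B$ and $x\in B\setminus b$. Follow the coordinate path from $x$ towards an end of $b$, and stop at the first site adjacent to $b$. If this site is not collinear with $b$, it is a corner of a plaquette in $B$ with side $b$. Otherwise two more steps reach such a corner without touching $b$.

The path and the plaquette contain at most $C\ell$ bonds, and each bond is used by at most $C\ell^{d+1}$ pairs $(x,b)$. We have $2\|s_b\phi\|\le\|(1-\pi_b)\phi\|$ for every $\phi$, and $s_bp_x=0$ for $x\in b$. Equation (\ref{local}) and the Schwarz inequality now give
\[
\av{\psi,\nu_Bh_B\psi}=\sum_{x,b}\|s_bp_x\psi\|^2\le C\ell^{d+2}\av{\psi,K_B\psi}.
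\]
\hfill$\square$

\subsection{Proof of Eq.~(\ref{excl})}

Since $\nu_B$ commutes with $K_B$, it is enough to consider a normalized $\psi$ with $\nu\ge2$ holes in $B$. Put $F(x,y)=\|p_xp_y\psi\|$ for $x\ne y$, and $F(x,x)=0$. Then
\be
\sum_{x,y\in B}F(x,y)^2=\nu(\nu-1),\qquad
\sum_{w\in B}\ \sum_{e\subset B,\ w\notin e}|p_w\psi|_e^2\le\nu\av{K_B}.
\label{count}
\ee
By (\ref{step}), the lattice Dirichlet form of $F$ on $B\times B$ is at most $C\nu\av{K_B}$. The Poincar\'e inequality on this product box shows that, for any subset $S$ containing a fixed fraction of its points,
\be
\nu(\nu-1)\le C\sum_SF^2+C\ell^2\nu\av{K_B}.
\label{poin}
\ee

Divide the ranges of the first two coordinates of $B$ into lower, middle and upper thirds. Choose four sites independently and uniformly, subject to these conditions on their first two coordinates:
\[
o:\ \text{(middle, middle)},\quad x:\ \text{(lower, lower)},\quad
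y:\ \text{(upper, lower)},\quad z:\ \text{(any, upper)}.
\]
Let $S$ be the set of possible pairs $(x,y)$. Join $o$ to $x$ and to $y$ by coordinate paths that begin with the first coordinate. Join $o$ to $z$ by one that begins with the second. These three arms meet only at $o$. Let $b=\{o,o'\}$ be the first bond of the arm to $z$.

Move one hole along the arms from $x$ to $z$, then the other from $y$ to $x$, and then the first from $z$ to $y$. Call the three paths $\gamma_1,\gamma_2,\gamma_3$. Each move shifts the contents of the other sites of its path one step backwards.

The content of $o$ enters the $x$ arm, returns to $o$, and ends at $o'$. The content of $o'$ goes to $o$, enters the $y$ arm, and ends at $o$. Apart from the two holes, all other contents return to their places. The total permutation is therefore $(x\,y)(o\,o')$, which acts as $-\pi_b$ on $p_xp_y\psi$. Applying (\ref{path}) to $p_y\psi$, $p_z\psi$ and $p_x\psi$ in turn gives
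\[
\|(1+\pi_b)p_xp_y\psi\|\le\sqrt2\Big(\sum_{e\in\gamma_1}|p_y\psi|_e+\sum_{e\in\gamma_2}|p_z\psi|_e+\sum_{e\in\gamma_3}|p_x\psi|_e\Big).
\]
Next let $\Pi$ be the plaquette spanned by $b$ and the first bond of the $x$ arm. It does not contain $y$. Applying (\ref{local}) to $p_y\psi$ gives
\[
\|(1-\pi_b)p_xp_y\psi\|\le C\sum_{e\in\gamma_1\cup\Pi}|p_y\psi|_e .
\]

The two left sides add up to at least $2F(x,y)$. Each sum on the right has at most $C\ell$ terms. In each sum the site of the stationary hole lies on none of the bonds, and is statistically independent of them. It takes a given value with probability at most $C\ell^{-d}$, and a given bond occurs with probability at most $C\ell^{1-d}$.

By the Schwarz inequality and (\ref{count}), the mean of $F^2$ over $S$ is at most $C\ell^{2-2d}\nu\av{K_B}$. Inserting this in (\ref{poin}) gives $\nu(\nu-1)\le C\ell^2\nu\av{K_B}$. \hfill$\square$

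\section{The sharp constant}

\subsection{Upper bound}

Fix $n$. In this subsection the constants $C_n$ and the required size of $U$ may depend on $n$. Let $r$ be the minimizer in (\ref{kappa}) for $\lambda=\lambda_1+\dots+\lambda_n$, and let $\Omega$ be the set of sites in a ball of radius $rR$.

The Dirichlet eigenfunctions of the ball are smooth up to the boundary. Sampling the first $n$ of them on the lattice and using the min-max principle gives $e_i(\Omega)\le\lambda_i(rR)^{-2}+C_nR^{-3}$ for $i\le n$.

Lemma 2 with no marks gives $E(\Lambda\setminus\Omega)-E_0\le J\|h_\Omega\|+C_nR^{-3}$. Cover $\Omega$ with cubes of side $\lfloor\sqrt R\rfloor$ and use (\ref{tile}). This gives $\|h_\Omega\|\le\varepsilon\omega(rR)^d+C_nR^{d-1/2}$. Hence (\ref{trial}) becomes
\be
nw_n\le\kappa(\lambda_1+\dots+\lambda_n)R^{-2}+C_nR^{-5/2}.
\label{upper}
\ee
The case $n=1$ is the upper bound in Theorem 1.

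\subsection{Lower bound in Theorem 1}

Set $\ell=\lfloor R^{2/3}\rfloor$ and $m=\ell^dR^{-1/6}$. Let $M$ be a multiple of $\ell$ between $R^{1+1/(2d)}$ and twice that number.

\emph{Confining the hole.} Choose a real function $\chi$, supported in a cube of side $M$ and zero on its outer layer, with $\sum\chi^2=1$ and $\sum|\nabla\chi|^2\le CM^{-2}$. Multiply a state with one mark by each translate of $\chi$, evaluated at the mark.

The squared norms of the resulting states add up to the original one. Their energies add up to the original energy within $CM^{-2}$, because only the hopping of the mark fails to commute with $\chi$. This is the IMS localization formula \cite{ims}.

For a localized state in the cube $\Omega$, the quadratic form of $H^{(1)}-(U-D)/2$ is that of $H_{\Lambda\setminus\Omega}+H[\Omega,\partial\Omega]$. Apply Lemma 2 and (\ref{sub}). Then divide $\Omega$ into cubic cells $B$ of side $\ell$, bound the $s_b$ between cells by $1$, and use (\ref{tile}) for $\Omega$. The errors are $\delta(\Omega)\le CR^{-5/2}$ and $JM^d/\ell\le CR^{-13/6}$. We obtain
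\be
H^{(1)}\ge E_0+\frac{U-D}2+\inf_\psi{\cal E}(\psi)-CR^{-2-\alpha},\qquad
{\cal E}(\psi)=\av{K_\Omega}+J\sum_B\av{\varepsilon\ell^d-h_B}.
\label{reduced}
\ee
Here $\psi$ is a normalized state of $\Omega$ with no doublons and one hole, which is not on the outer layer. All terms of ${\cal E}$ are nonnegative.

\emph{Selecting the polarized cells.} Take smooth real functions with $F_0^2+F_1^2=1$, such that $F_0(s)=1$ for $|s|\le1$ and $F_1(s)=1$ for $|s|\ge2$. For a set $G$ of cells define
\[
F_G=\prod_{B\in G}F_0(h_B/m)\prod_{B\notin G}F_1(h_B/m).
\]
These operators commute with every $h_B$ and every $p_x$, and $\sum_GF_G^2=1$.

Each $F_i$ is a constant plus a smooth function of compact support. Its Fourier representation gives $\|[F_i(h_B/m),X]\|\le Cm^{-1}\|[h_B,X]\|$ for any operator $X$. Locality gives $\|[h_B,[h_B,k_b]]\|\le C$. For one cell, writing $F_i$ for $F_i(h_B/m)$, it follows that
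\[
\Big\|k_b-\sum_iF_ik_bF_i\Big\|=\frac12\Big\|\sum_i[F_i,[F_i,k_b]]\Big\|\le Cm^{-2}.
\]
A bond meets at most two cells, and $X\mapsto\sum_iF_iXF_i$ is a contraction. So $k_b-\sum_GF_Gk_bF_G$ also has norm at most $Cm^{-2}$. It is supported on the range of $\theta_b$, and $\sum_b\theta_b\le2d$ when there is one hole. Therefore
\[
\sum_G{\cal E}(F_G\psi)\le{\cal E}(\psi)+Cm^{-2}\le{\cal E}(\psi)+CR^{-7/3}.
\]

It thus suffices to bound ${\cal E}(\psi)$ for a normalized $\psi$ in the range of a single $F_G$. We may assume that ${\cal E}(\psi)\le\kappa_dR^{-2}$. Let $V$ be the number of sites in the cells of $G$. In these cells $h_B\le2m$, so the exchange term of ${\cal E}$ is at least $JV(\varepsilon-2R^{-1/6})$. Hence $V\le CR^d$, and
\be
{\cal E}(\psi)\ge\av{K_\Omega}+J\varepsilon V-CR^{-13/6}.
\label{KV}
\ee
In the other cells $h_B\ge m$. By (\ref{nag}), the probability of finding the hole there is
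\be
\sum_{B\notin G}\av{\nu_B}\le C\ell^{d+2}m^{-1}\av{K_\Omega}\le CR^{-1/2}.
\label{leak}
\ee

\emph{The scalar problem.} Put $\phi(x)=\|p_x\psi\|$, extended by zero to $\mathbb Z^d$. Then $\sum\phi^2=1$, and (\ref{step1}) gives $\sum|\nabla\phi|^2\le\av{K_\Omega}$.

Let $\Phi$ be the multilinear interpolation of $\phi$. Each partial derivative of $\Phi$ is a convex combination of lattice differences, so $\int|\nabla\Phi|^2\le\av{K_\Omega}$. Also, $\Phi$ is within $C\av{K_\Omega}^{1/2}\le C/R$, in $L^2$, of the function that equals $\phi(x)$ on the unit cube centered at $x$.

The unit cubes centered at the sites of $G$ form a set $\hat G$ of volume $V$. By (\ref{leak}), the $L^2$ norm of $\Phi$ is at most $CR^{-1/4}$ outside $\hat G$ and at least $1-CR^{-1/4}$ on $\hat G$.

Let $\Psi=\max(\Phi-R^{-d/2-1/6},0)$. Since $V\le CR^d$, we have $\|\Psi\|_2\ge1-CR^{-1/6}$. By Chebyshev's inequality outside $\hat G$, the set where $\Psi>0$ has volume at most $V+CR^{d-1/6}$. Write this last number as $\omega(rR)^d$.

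The Faber--Krahn inequality states that the ball has the smallest first Dirichlet eigenvalue among open sets of given volume. It gives
\[
\av{K_\Omega}\ge\int|\nabla\Psi|^2\ge(1-CR^{-1/6})\frac{\lambda_1}{(rR)^2}.
\]
Inserting this in (\ref{KV}) and using $JR^d=R^{-2}$,
\[
{\cal E}(\psi)\ge(1-CR^{-1/6})\Big(\frac{\lambda_1}{r^2}+\varepsilon\omega r^d\Big)R^{-2}-CR^{-13/6}
\ge\kappa_dR^{-2}-CR^{-13/6}.
\]
Equation (\ref{reduced}) and Lemma 1, with $n=1$ and $E'=E_0$, now give $w_1\ge\kappa_dR^{-2}-CR^{-2-\alpha}$. \hfill$\square$

\subsection{Proof of Theorem 3}

The function $\kappa(\lambda)$ is proportional to $\lambda^{d/(d+2)}$. By Theorem 1 and (\ref{upper}), $w_1-w_n$ is at least a positive multiple of $R^{-2}$, for large $U$, whenever
\be
\lambda_1+\dots+\lambda_n<n^{1+2/d}\lambda_1 .
\label{crit}
\ee
Weyl's law gives
\[
\lim_{n\to\infty}n^{-1-2/d}\sum_{i\le n}\lambda_i=\lambda_*=\frac d{d+2}\,4\pi^2\omega^{-4/d}.
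\]
The argument of Li and Yau \cite{ly} shows that $\lambda_*<\lambda_1$. The momentum density of the normalized ground state of the unit ball is at most $\omega/(2\pi)^d$. Among probability densities with this bound, the smallest second moment is $\lambda_*$. It is attained only by a step function, whereas the actual density is continuous. Thus (\ref{crit}) holds for some $n$ depending only on $d$, and $\Delta_1-\Delta_{\rm pl}\ge2(w_1-w_n)\ge cR^{-2}$.

The pair binding energy is $2(w_1-w_2)$. The Dirichlet eigenvalues are squares of Bessel zeros. For $d=3$ they are $\lambda_1=\pi^2$ and $\lambda_2=(4.4934\ldots)^2$, so
\[
\lambda_1+\lambda_2<30.1<31.3<2^{5/3}\lambda_1,
\]
which is (\ref{crit}) with $n=2$. For $d=2$ they are $\lambda_1=(2.40482\ldots)^2$ and $\lambda_2=(3.83170\ldots)^2$. Since $\varepsilon\ge1$,
\[
2\kappa(\lambda_1)-\kappa(\lambda_1+\lambda_2)
=2\sqrt{\pi\varepsilon}\,\big(2\sqrt{\lambda_1}-\sqrt{\lambda_1+\lambda_2}\big)>1.01 .
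\]
As $R^{-2}=\sqrt J$ in two dimensions, the binding energy exceeds $\sqrt J$ for large $U$. \hfill$\square$

\end{document}
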